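\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qbar}{{\overline{\mathbb Q}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Ohat}{\widehat{\mathcal O}}
\newcommand{\p}{\mathfrak p}
\newcommand{\PP}{\mathfrak P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Nm}{\operatorname{Nm}}
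\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title[Ordinary primes in every Frobenius class]{Ordinary primes in every Frobenius class\\ for abelian varieties with extra endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety of dimension $g\geq 3$ over a number field, with multiplication of signature $(g-1,1)$ by an imaginary quadratic field~$E$. For $g=3$, Fit\'e proved that $A$ has a positive density of ordinary primes. His argument and its extensions to higher dimension produce primes of residue degree one. We prove that the rational primes below an ordinary prime of $A$ have lower Dirichlet density at least $1/(2g)$, whatever the field of definition, and that this constant is optimal. If $A$ has no further endomorphisms, a proportion at least $1/g$ of the primes is ordinary in every Frobenius class that is trivial on~$E$. Both statements follow from a sharp bound for the mean rank of the Cartier operator, valid for any field of multiplications and any signature. The bound also gives new cases of Serre's conjecture on ordinary primes. Its proof uses an interpolation determinant in place of $\ell$-adic representations.
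\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety of dimension $g\geq 1$ over a number field $k\subseteq\Qbar\subseteq\C$, and write $\End^0$ for $\End\otimes\,\Q$. A prime $\p$ of good reduction is \emph{ordinary} for $A$ if the reduction $A_\p$ has $p$-rank $g$. This happens exactly when the Cartier operator is bijective on $H^0(A_\p,\Omega^1)$. A conjecture attributed to Serre predicts that the ordinary primes have positive density.

The conjecture holds for $g\leq 2$ by work of Serre, Katz, and Ogus (see \cite{Ogu82}, and \cite{Saw16} for the exact density), for varieties with complex multiplication, and in the cases treated in \cite{Noo95} and \cite{Pin98}. Fit\'e \cite[Thm.~1]{Fit24} proved it for threefolds with multiplication by an imaginary quadratic field. Cantoral Farf\'an, Li, Mantovan, Pries, and Tang \cite{CLMPT25} then obtained density~$1$ over a finite extension of $k$ whenever $\End^0(A_\Qbar)$ is a CM field of simple signature. This includes imaginary quadratic fields of signature $(g-1,1)$. For varieties of $\GL_2$-type there are partial results in \cite{Suh20}, \cite[Thm.~3]{Fit24}, and \cite{WZ25}.

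The arguments of \cite{Fit24} and \cite{CLMPT25} play the divisibility of a Frobenius trace against the Weil bound, and for this they need $\p$ to have absolute degree one. The other primes have density zero in $k$, but from the point of view of $\Q$ they may be the great majority. If $k$ is Galois, the primes of degree one cover only a set of rational primes of density $1/[k:\Q]$. Our aim is to prove a form of Fit\'e's theorem which includes the primes of all degrees and whose constant does not depend on~$k$.

We first say how primes will be counted. Let $K$ be a Galois number field. For an unramified prime $\PP$ of $K$, let $p$ be its residue characteristic and $\Frob_\PP\in\Gal(K/\Q)$ its Frobenius element. Given a nonempty subset $X$ of $\Gal(K/\Q)$ and a bounded real function $\varphi$ on the primes of~$K$, define the \emph{lower mean}
\begin{equation}\label{equation: mean}
\mu_X(\varphi)=\liminf_{L\to\infty}\ \liminf_{T\to\infty}\ \frac{1}{|X|\log L}\sum_{\substack{\Frob_\PP\in X\\ T/L<p\leq T}}\varphi(\PP)\,\frac{\log\Nm(\PP)}{p}\,,
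\end{equation}
where $L$ and $T$ run over the integers. The Chebotarev density theorem gives $\mu_X(1)=1$. We write $\mu_\sigma$ when $X=\{\sigma\}$. The \emph{lower proportion in $X$} of a set of primes is the lower mean of its characteristic function.

Let $E$ be a number field with a unital embedding into $\End^0(A_\Qbar)$. We call a Galois number field $K$ \emph{admissible} if it contains $k$, the conjugates of $E$, and a field of definition of all the endomorphisms of $A_\Qbar$. Then $H^0(A_K,\Omega^1)$ is the direct sum of the eigenspaces $\Omega_\tau$ on which $E$ acts through the embeddings $\tau\colon E\hookrightarrow K$. The integers $r_\tau=\dim\Omega_\tau$ form the \emph{signature} of $(A,E)$. They satisfy
$$
r_\tau+r_{\overline\tau}=n\,,\qquad\text{where}\quad n=\frac{2g}{[E:\Q]}\,.
$$

\begin{theorem}\label{theorem: main}
Let $A$ be an abelian variety of dimension $g\geq 3$ over a number field~$k$. Suppose that $\End^0(A_\Qbar)$ contains an imaginary quadratic field $E$ with signature $(g-1,1)$ or $(g,0)$, and let $K$ be admissible.
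\begin{enumerate}[i)]
\item The ordinary primes have lower proportion at least $1/g$ in every subgroup of $\Gal(K/E)$.
\item If $E$ contains the center of $\End^0(A_\Qbar)$, then they have lower proportion at least $1/g$ in $\{\sigma\}$ for every $\sigma\in\Gal(K/E)$.
\item The set of rational primes lying below an ordinary prime of $A$ has lower Dirichlet density at least $1/(2g)$.
\end{enumerate}
The constants in i) and iii) are optimal for every $g$ and every $E$.
\end{theorem}

For $g=3$ the condition on the signature is automatic, and part i) for the trivial subgroup implies \cite[Thm.~1]{Fit24}. Part iii) says, for instance, that a Picard curve over any number field has an ordinary prime above at least one sixth of the rational primes. Almost no prime with Frobenius element outside $\Gal(K/E)$ is ordinary, so part ii) covers every class in which infinitely many ordinary primes can occur. In particular, if $k$ is Galois and contains $E$, it gives infinitely many ordinary primes of $k$ of degree $f$ for every $f$ which is the order of an element of $\Gal(k/E)$.

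Theorem~\ref{theorem: main} is a case of an estimate which holds for all fields $E$ and all signatures. For almost all $\PP$, the Cartier operator modulo $\PP$ sends the reduction of $\Omega_{\sigma\tau}$ to that of $\Omega_\tau$, where $\sigma=\Frob_\PP$. Let $h_\tau(\PP)$ be the rank of this map.

\begin{theorem}\label{theorem: rank}
Let $A$ be an abelian variety over a number field, $E$ a subfield of $\End^0(A_\Qbar)$, $K$ an admissible field, and $\tau$ an embedding of $E$ into $K$.
\begin{enumerate}[i)]
\item If $E$ contains the center of $\End^0(A_\Qbar)$, then
$$
\mu_\sigma(h_\tau)\geq \frac{r_\tau\, r_{\sigma\tau}}{n}\qquad\text{for every }\sigma\in\Gal(K/\Q)\,.
$$
\item In general, $\mu_H(h_\tau)\geq r_\tau^2/n$ for every subgroup $H$ of $\Gal(K/\tau E)$. Equality holds if $H=\Gal(K/\tau E)$ and $A_\Qbar$ has complex multiplication by a field containing~$E$.
\end{enumerate}
\end{theorem}

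Taking $\sigma$ in $\Gal(K/k)$ gives information on primes of degree one, and so on Serre's conjecture itself. Suppose that $E=\End^0(A_\Qbar)$ is a field. The absolute Galois group $G_k$ acts on $E$, and it permutes the eigenspaces by the rule
\begin{equation}\label{equation: star}
\sigma(\Omega_\tau)=\Omega_{\sigma*\tau}\,,\qquad (\sigma*\tau)(e)=\sigma\big(\tau(\sigma^{-1}e)\big)\,.
\end{equation}
Let $J$ be the set of embeddings $\tau$ with $0<r_\tau<n$.

\begin{theorem}\label{theorem: polyball}
Let $A$ be an abelian variety over a number field $k$ such that $\End^0(A_\Qbar)$ is a field and $r_\tau=1$ for some $\tau\in J$. Suppose that some $\sigma\in G_k$ satisfies $r_{\sigma\tau}=r_\tau$ for all $\tau$ and acts transitively, through \eqref{equation: star}, on $J$ modulo complex conjugation. Then the primes of $k$ which are ordinary for $A$ have positive lower density.
\end{theorem}

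In the simple signatures of \cite{CLMPT25}, the set $J$ has at most one conjugate pair. Here it may have any number of pairs. For varieties of $\GL_2$-type we can allow two orbits, by adding an $\ell$-adic argument.

\begin{theorem}\label{theorem: GL2}
Let $A$ be an abelian variety of dimension $g$ over a number field $k$ such that $\End^0(A)$ contains a field $E$ of degree $g$. Suppose that the center $Z$ of $\End^0(A_\Qbar)$ is a totally real field, and that some element of $G_k$ has at most two orbits on the embeddings of $Z$ into $\Qbar$. Then the primes of $k$ which are ordinary for $A$ have positive lower density.
\end{theorem}

Wang and Zhang \cite[Thm.~1.3]{WZ25} reach this conclusion, for $A$ absolutely simple, from an element which has one orbit, or two orbits of the same length, on the embeddings of $E$. In dimension three the last two theorems leave a single configuration among the varieties with extra endomorphisms.

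\begin{corollary}\label{corollary: threefolds}
Let $A$ be an abelian threefold over a number field $k$ with $\End(A_\Qbar)\neq\Z$. Then the primes of $k$ which are ordinary for $A$ have positive lower density, except possibly when $\End^0(A_\Qbar)$ is a totally real cubic field whose three eigenlines in $H^0(A_\Qbar,\Omega^1)$ are all defined over $k$.
\end{corollary}

We have not been able to remove this exception, nor to raise the proportion $1/g$ in Theorem~\ref{theorem: main}~ii) to the value $1$ that one expects. Remark~\ref{remark: limits} explains where the method stops.

The proof of Theorem~\ref{theorem: rank} belongs to the line of the algebraization theorems of D.~and G.~Chudnovsky \cite{CC85} and Bost \cite{Bos01}, which were extended to sets of primes of given density in \cite{Her12} and \cite{Tan18}. As in those works, we compare the denominators of formal integrals, which the Cartier operator controls, with the growth of theta functions. We do so by means of an interpolation determinant in the sense of Laurent \cite{Lau91}. To single out one Frobenius element we give the local coordinates very unequal weights. The model for this device is the recent exclusion of Landau--Siegel zeros \cite{Ope26} (see also \cite{Ban26}), where it is applied to the Frobenius congruence between algebraic integers. Here it is applied to one block of the Cartier operator of $A\otimes_EK$.

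\subsection*{Notation and terminology.} ``Almost all'' means all but finitely many. We write $v_\PP$ for the normalized valuation at $\PP$ and $\F_\PP$ for the residue field. A subscript $\PP$ denotes reduction modulo $\PP$, which for the objects we consider makes sense at almost all~$\PP$. For a multi-index $\alpha$, we let $|\alpha|$ be the sum of its entries.

We will use the following properties of \eqref{equation: mean}. The lower mean is superadditive in $\varphi$, and $\mu_X$ is at least the average of the $\mu_\sigma$ for $\sigma\in X$. It does not change if $K$ is enlarged and $X$ is replaced by its preimage. Suppose that a set of primes with Frobenius elements in $X$ has lower proportion $\delta>0$ in $X$, and let $S$ be the set of rational primes below it. Given $\varepsilon>0$, there is an $L>1$ such that for all large~$T$
$$
\sum_{p\in S,\ T/L<p\leq T}\frac{\log p}{p}\geq(\delta-\varepsilon)\frac{|X|}{[K:\Q]}\log L\,.
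$$
Hence $S$ has positive lower natural density and, by partial summation, lower Dirichlet density at least $\delta|X|/[K:\Q]$. If $X\subseteq\Gal(K/k)$, the primes of $k$ below the set have degree one, so they have positive lower density in $k$.

\section{Transcendence theoretic input}\label{section: transcendence}

In this section $K\subseteq\C$ is any number field, $B$ is an abelian variety over $K$ of dimension $d$, and $W$ is a subspace of $H^0(B,\Omega^1)$ of dimension $b\geq 1$. We need the usual semistability hypothesis of transcendence theory, in the following form.

\begin{definition}
For an abelian subvariety $B'$ of $B_\C$, let $W(B')$ be the space of forms in $W\otimes\C$ whose restriction to $B'$ is zero. We say that $W$ is \emph{balanced} if $\dim W(B')\leq (b/d)\codim B'$ for every $B'$.
\end{definition}

Fix a projectively normal embedding of $B$ over $K$, given by a basis $s_0,s_1,\dots$ of sections of a line bundle $\mathcal L$ with $s_0(0)\neq0$, and put $x_i=s_i/s_0$. Let $\Ohat$ be the completion of the local ring $\Oo_{B,0}$ and $\mm$ its maximal ideal. Fix a basis $\omega_1,\dots,\omega_b$ of $W$ and define $y_j\in\mm$ by $dy_j=\omega_j$.

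Over $\C$ we identify $\Ohat$ with a ring of power series in linear coordinates $z_1,\dots,z_d$ on $\Lie B_\C$, by means of the exponential map. The $y_j$ become linear forms. The sections of $\mathcal L^D$ become theta functions, which we call \emph{of level $D$}. Their factors of automorphy are the $D$-th powers of those of level $1$, which are exponentials of affine functions of $z$. We let $\theta_i$ correspond to $s_i$, and normalize so that $\theta_0(0)=1$.

\begin{proposition}[After Philippon]\label{proposition: zero}
Suppose that $W$ is balanced. There is a constant $c_1\geq1$ with the following property. Let $D\geq L\geq1$ be integers and let $\vartheta_\nu$, for $|\nu|\leq L$, be theta functions of level $D$, not all zero. Then $f=\sum_\nu\vartheta_\nu y^\nu$ vanishes at $0$ to order at most $c_1DL^{b/d}$.
\end{proposition}

\begin{proof}
Let $G=\Ga^b\times B_\C$ and $\Gamma=\{(y(z),z)\}\subseteq\Lie G$. The function $f$ is the restriction to $\exp(\Gamma)$ of a polynomial of bidegree $(L,D)$ which is not identically zero on $G$. Every connected algebraic subgroup of $G$ has the form $V\times B'$, with $V$ a vector subgroup and $B'$ an abelian subvariety. In this setting the zero estimate \cite[Thm.~2.1]{Phi86} says the following. If $f$ vanishes at $0$ to order greater than $(b+d)S$, with $S\geq 1$ an integer, then there is such a subgroup $G'=V\times B'\neq G$ for which
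$$
S^{m}\,L^{\dim V}D^{\dim B'}\leq c\,L^bD^d\,.
$$
Here $m$ is the codimension of $\Gamma\cap\Lie G'$ in $\Gamma$, and $c\geq1$ depends only on $G$ and its embedding.

Put $u=\codim V$ and $e=\codim B'$, so that $S^m\leq cL^uD^e$. The linear forms vanishing on $V$ make up a subspace of $W\otimes\C$ of dimension $u$. Let $\kappa$ be the dimension of its intersection with $W(B')$. Then $m=e+u-\kappa$, and $\kappa\leq be/d$ since $W$ is balanced. If $e=0$, then $\kappa=0$ and $u\geq 1$, whence $S\leq cL$. If $e\geq1$ and $S\geq L$, then
$$
S^e\leq cL^\kappa D^e\leq c\,(DL^{b/d})^e\,.
$$
As $L\leq D$, in every case $S\leq cDL^{b/d}$.
\end{proof}

Next we need an interpolation estimate, of the type studied in \cite{Fis05}. We deduce it from the zero estimate by differentiating through the addition law, a device of Baker, Coates, and Anderson.

\begin{proposition}\label{proposition: interpolation}
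Suppose that $W$ is balanced. There is a constant $c_2>0$ such that, for all integers $D\geq L\geq1$ and $1\leq T\leq c_2DL^{b/d}$, the monomials $x^\eta y^\nu$ with $|\eta|\leq 2D$ and $|\nu|\leq L$ span $\Ohat/\mm^T$.
\end{proposition}

\begin{proof}
We may extend scalars to $\C$. Let $\Theta(D,L)$ be the space of functions $\sum_{|\nu|\leq L}\vartheta_\nu y^\nu$ with $\vartheta_\nu$ of level $D$. By projective normality the monomials in the statement span $\theta_0^{-2D}\Theta(2D,L)$. Since $\theta_0$ is a unit, it is enough to show that $\Theta(2D,L)$ maps onto $\C[[z]]/\mm^T$.

Order the exponents by total degree and then lexicographically. Call \emph{initial exponent} of a nonzero series the least exponent occurring in it. Put $Y=DL^{b/d}$. By Proposition~\ref{proposition: zero},
$$
\dim\Theta(D,L)=h^0(\mathcal L^D)\binom{L+b}{b}\geq \frac{Y^d}{b!}\,.
$$
This dimension is the number of initial exponents of elements of $\Theta(D,L)$, and by the same proposition they all lie in $[0,c_1Y]^d$. At most $dT(2c_1Y)^{d-1}$ integer points of this cube have a coordinate smaller than $T$. If $c_2$ is small enough, this is less than $Y^d/b!$. So some $f\in\Theta(D,L)$ has an initial exponent $\alpha$ with all entries at least~$T$.

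Let $\gamma$ be an exponent with $|\gamma|<T$, let $\beta=\alpha-\gamma$, and put
$$
f_\gamma(z)=\partial_{z'}^{\beta}\Big(f(z+z')\,\theta_0(z-z')^D\Big)\Big|_{z'=0}\,.
$$
If $\vartheta$ has level $D$, then $\vartheta(z+z')\theta_0(z-z')^D$ is a theta function of level $2D$ in $z$ for every $z'$, and the same holds for its derivatives in $z'$. As the $y_j$ are linear, it follows that $f_\gamma\in\Theta(2D,L)$. By the Leibniz rule, $f_\gamma\equiv\theta_0^D\,\partial^\beta f$ modulo $\mm^{|\gamma|+1}$. Thus $f_\gamma$ has initial exponent $\gamma$, and the $f_\gamma$ form a basis of $\C[[z]]/\mm^T$.
\end{proof}

Now let $U$ be a subspace of $\Lie B$ of dimension $a\geq1$. For almost every prime $\PP$ of $K$, the Cartier operator $C$ acts $p^{-1}$-linearly on $H^0(B_\PP,\Omega^1)$. Let $h(\PP)$ be the rank of the pairing
$$
W_\PP\times U_\PP\longrightarrow\F_\PP\,,\qquad(\omega,u)\longmapsto\langle C\omega,u\rangle\,.
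$$
The following proposition is the core of the paper.

\begin{proposition}\label{proposition: core}
If $W$ is balanced, then
$$
\liminf_{L\to\infty}\ \liminf_{T\to\infty}\ \frac1{\log L}\sum_{T/L<p\leq T}h(\PP)\,\frac{\log\Nm(\PP)}{p}\ \geq\ [K:\Q]\,\frac{ab}{2d}\,,
$$
where the sum runs over primes $\PP$ of $K$.
\end{proposition}

\begin{proof}
\emph{Step 1: the determinant.} Choose a basis of $\Lie B$ whose first $a$ vectors span $U$. Let $z_1,\dots,z_d\in\mm$ be the primitives of the dual basis of invariant forms. Fix an integer $M\geq1$ and choose $t_1,\dots,t_d\in\Oo_{B,0}$ with
\begin{equation}\label{equation: parameters}
t_i\equiv z_i\pmod{\mm^{M+1}}\,.
\end{equation}
Next fix an integer $L\geq2$, and let $T$ be an integer which is large in terms of all these choices. Implied constants may depend on $M$ and the $t_i$, but not on $L$ or $T$. Put $D=\lceil T/(c_2L^{b/d})\rceil$. Then $D\geq L$ and $DL^{b/d}=O(T)$.

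Define the weight of an exponent $\alpha\in\Z_{\geq0}^d$ by
$$
w(\alpha)=\alpha_1+\dots+\alpha_a+M(\alpha_{a+1}+\dots+\alpha_d)\,.
$$
Let $I$ be the set of exponents of weight less than $T$, let $N=|I|$, and let $Q=\sum_{\alpha\in I}\alpha_1$. By symmetry $\sum_{\alpha\in I}\alpha_i=Q$ for every $i\leq a$. From the position of the centroid of a simplex we get
\begin{equation}\label{equation: centroid}
Q\sim\frac{NT}{d+1}\qquad\text{as }T\to\infty\,.
\end{equation}

Let $\fa\subseteq\Ohat$ be the ideal generated by the $t^\alpha$ with $\alpha\notin I$. It contains $\mm^T$. By Proposition~\ref{proposition: interpolation}, there are monomials $f_1,\dots,f_N$ of the form $x^\eta y^\nu$, with $|\eta|\leq2D$ and $|\nu|\leq L$, which form a basis of $\Ohat/\fa$. Hence
$$
\Delta=\det\big(\text{coefficient of $t^\alpha$ in $f_i$}\big)_{1\leq i\leq N,\ \alpha\in I}
$$
is a nonzero element of $K$. By \eqref{equation: parameters}, $t^\alpha-z^\alpha$ involves only monomials of weight greater than $w(\alpha)$, in either set of coordinates. So neither $\fa$ nor $\Delta$ changes if we replace $t$ by $z$ in their definitions.

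\emph{Step 2: the infinite places.} Let $\iota\colon K\hookrightarrow\C$ be an embedding, and let $\theta_i$ now denote the theta functions of $B\otimes_\iota\C$. They satisfy $\log|\theta_i(z)|\leq O(1+\|z\|^2)$. Multiplication by $\theta_0^{2D}$ is unipotent on $\C[[z]]/\fa$, so $\iota(\Delta)$ can be computed from the Taylor coefficients of the entire functions $\theta_0^{2D}f_i$. On the polydisc of radius $R=L^{b/(2d)}$ we have
$$
\log|\theta_0^{2D}f_i|\leq O\big(DR^2+L\log(2R)\big)=O(T)\,.
$$
By Cauchy's inequality, the coefficient of $z^\alpha$ is at most $e^{O(T)}R^{-|\alpha|}$ in absolute value. Since $\sum_{\alpha\in I}|\alpha|\geq aQ$ and $\log N!=O(NT)$, we obtain
\begin{equation}\label{equation: arch}
\log|\iota(\Delta)|\leq-\frac{ab}{2d}\,Q\log L+O(NT)\,.
\end{equation}

\emph{Step 3: small and large primes.} The $x_i$ and the $\partial y_j/\partial t_i$ lie in $\Oo_{B,0}$, so they are algebraic power series in $t$. By Eisenstein's theorem there is an integer $q\geq1$ such that the coefficient of $t^\alpha$ in each of them lies in $q^{-|\alpha|-1}\Oo_K$. Integrating, we see that every entry of the matrix defining $\Delta$ becomes integral on multiplication by $q^{T+2D}\lcm(1,\dots,T)^L$. Therefore $v_\PP(\Delta)\geq0$ when $p>T$. Moreover, Chebyshev's estimate gives
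$$
L\sum_{p\leq T/L}\Big\lfloor\frac{\log T}{\log p}\Big\rfloor\log p\ \leq\ L\sum_{p\leq T/L}\log p+L\sqrt T\log T=O(T)\,.
$$
It follows that
\begin{equation}\label{equation: small}
-\sum_{\PP\,:\ p\notin(T/L,\,T]}v_\PP(\Delta)\log\Nm(\PP)\leq O(NT)\,.
\end{equation}

\emph{Step 4: the remaining primes.} Let $T/L<p\leq T$ and write $h=h(\PP)$. We claim that
\begin{equation}\label{equation: local}
-v_\PP(\Delta)\leq\frac1p\Big(hQ+\frac{NT}{M}\Big)\,.
\end{equation}
Let $\Oo$ be the localization of $\Oo_K$ at $\PP$. As $T$ is large, we have $p^2>T$ and $p\nmid q$, and $\PP$ is unramified. For the same reason $B$ extends to an abelian scheme over $\Oo$, on which the $t_i$ are coordinates along the zero section and the $dz_i$ are a basis of the invariant forms, and the $\omega_j$ reduce to a basis of $W_\PP$.

Write $C\omega_j=\sum_i\lambda_{ji}\,dz_i$ with $\lambda_{ji}\in\F_\PP$. The submatrix of $(\lambda_{ji})$ with $i\leq a$ has rank $h$. If we apply one and the same element of $\GL_a(\Oo)$ to $z_1,\dots,z_a$ and to $t_1,\dots,t_a$, then \eqref{equation: parameters} and $\fa$ are preserved and $\Delta$ is multiplied by a unit of $\Oo$. We may thus assume that $\lambda_{ji}=0$ for $h<i\leq a$ and all $j$.

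Fix $j$ and write $y_j=\sum_{\alpha\neq0} c_\alpha t^\alpha$, so that $\omega_j=\sum_{\alpha,i}\alpha_ic_\alpha t^\alpha\,dt_i/t_i$. All the $\alpha_ic_\alpha$ lie in $\Oo$. Hence $c_\alpha\in\Oo$ unless $\alpha=p\beta$ for some $\beta$. If $\alpha=p\beta$ lies in $I$, then $0<|\beta|<p$, and so $pc_\alpha\in\Oo$. The expression of the Cartier operator in coordinates is
$$
C\omega_j=\sum_{\beta,i}\big(p\beta_ic_{p\beta}\bmod\PP\big)^{1/p}\;t^\beta\,\frac{dt_i}{t_i}\,.
$$
On the other hand, by \eqref{equation: parameters}, $C\omega_j$ equals $\sum_i\lambda_{ji}\,dt_i$ up to terms $t^\beta dt_i/t_i$ with $|\beta|>M$. Compare the two expressions when $p\beta\in I$ and $|\beta|\leq M$. If $\beta$ is the $i$-th unit vector, we get $pc_{p\beta}\equiv\lambda_{ji}^p\pmod\PP$. If $|\beta|\geq2$, we get $pc_{p\beta}\equiv0\pmod\PP$, that is, $c_{p\beta}\in\Oo$.

For $\alpha\in I$ we therefore have $v_\PP(c_\alpha)\geq-1$, and equality can hold only if $t^\alpha=t_i^p$ with $i\leq h$, or if $w(\alpha)\geq Mp$. In all cases
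$$
-v_\PP(c_\alpha)\leq\Lambda(\alpha):=\frac{\alpha_1+\dots+\alpha_h}{p}+\frac{w(\alpha)}{Mp}\,.
$$
The function $\Lambda$ is additive and nonnegative, $I$ is stable under decreasing an entry, and the $x_i$ lie in $\Oo[[t]]$. So the coefficient of $t^\alpha$ in each $f_i$ obeys the same bound for $\alpha\in I$. Thus $-v_\PP(\Delta)\leq\sum_{\alpha\in I}\Lambda(\alpha)$, which gives \eqref{equation: local}.

\emph{Step 5: the product formula.} We have $\sum_\iota\log|\iota(\Delta)|=\sum_\PP v_\PP(\Delta)\log\Nm(\PP)$. With \eqref{equation: arch}, \eqref{equation: small}, and \eqref{equation: local}, this yields
$$
[K:\Q]\,\frac{ab}{2d}\,Q\log L\leq\sum_{T/L<p\leq T}\Big(h(\PP)Q+\frac{NT}{M}\Big)\frac{\log\Nm(\PP)}{p}+O(NT)\,.
$$
The sum of $\log\Nm(\PP)/p$ over this range tends to $[K:\Q]\log L$ as $T\to\infty$. Dividing by $Q$ and using \eqref{equation: centroid}, we find
$$
\liminf_{T\to\infty}\sum_{T/L<p\leq T}h(\PP)\frac{\log\Nm(\PP)}{p}\geq[K:\Q]\Big(\frac{ab}{2d}-\frac{d+1}{M}\Big)\log L-O(1)\,.
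$$
It remains to divide by $\log L$, let $L\to\infty$, and then let $M\to\infty$.
\end{proof}

\section{Eigendifferentials and the Cartier operator}\label{section: eigen}

We begin with the source of balanced subspaces that we will use.

\begin{proposition}\label{proposition: balanced}
Let $B$ be an abelian variety over a number field $K$, and let $F$ be a subfield of $\End^0(B)$ containing the center of $\End^0(B_\C)$. Then every nonzero eigenspace $W\subseteq H^0(B,\Omega^1)$ of $F$ is balanced.
\end{proposition}

\begin{proof}
With the notation of \S\ref{section: transcendence}, put $\psi(B')=\dim W(B')-(b/d)\codim B'$. For abelian subvarieties $B'$ and $B''$ we have
$$
W(B'+B'')=W(B')\cap W(B'')\,,\qquad W\big((B'\cap B'')^0\big)\supseteq W(B')+W(B'')\,.
$$
Hence $\psi(B'+B'')+\psi((B'\cap B'')^0)\geq\psi(B')+\psi(B'')$. The subvarieties at which $\psi$ is maximal are therefore stable under sums, and there is a largest one $B_0$.

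Let $\mathcal E=\End^0(B_\C)$, let $Z$ be its center, and let $\mathcal C$ be the centralizer of $F$ in $\mathcal E$. The units of $\mathcal C$ preserve $W\otimes\C$, hence $\psi$, and hence $B_0$. They span $\mathcal C$. So the right ideal $\mathcal I$ of elements of $\mathcal E$ with image in $B_0$ is a submodule of $\mathcal E$ over $\mathcal C\otimes_Z\mathcal E^{\mathrm{op}}$.

Since $Z\subseteq F$, the algebra $\mathcal E$ is central simple over the field $Z$. By the double centralizer theorem, $\mathcal C$ is simple and its centralizer is $F$. Thus $\mathcal C\otimes_Z\mathcal E^{\mathrm{op}}$ is a simple algebra, and its module $\mathcal E$ has the field $F$ as ring of endomorphisms. This module is therefore simple, and $\mathcal I$ is $0$ or $\mathcal E$. By Poincar\'e reducibility $B_0$ is $0$ or $B_\C$. In both cases $\psi(B_0)=0$.
\end{proof}

Now let $A$, $E$, and an admissible field $K$ be as in the Introduction. For almost all $\PP$, the space $\Omega_\PP=H^0(A_\PP,\Omega^1)$ is the direct sum of the reductions $\Omega_{\tau,\PP}$. Let $\sigma=\Frob_\PP$. The Cartier operator is $p^{-1}$-linear and commutes with the endomorphisms of $A$, and $\sigma\tau(e)\equiv\tau(e)^p\pmod\PP$ for integral $e\in E$. So $C$ sends $\Omega_{\sigma\tau,\PP}$ into $\Omega_{\tau,\PP}$, as stated in the Introduction, and
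$$
h_\tau(\PP)=\dim\big(C(\Omega_\PP)\cap\Omega_{\tau,\PP}\big)\,.
$$
In particular, $\PP$ is ordinary if and only if $h_\tau(\PP)=r_\tau$ for all $\tau$. Two standard symmetries reduce the number of these conditions.

\begin{proposition}\label{proposition: symmetries}
The following hold for almost all $\PP$, where $\sigma=\Frob_\PP$.
\begin{enumerate}[i)]
\item If $E$ is a CM field and $r_{\sigma\tau}=r_\tau$, then $r_\tau-h_\tau(\PP)=r_{\overline\tau}-h_{\overline\tau}(\PP)$.
\item If $E$ is stable under $G_k$ and $\sigma\in\Gal(K/k)$, then $r_{\sigma*\tau}=r_\tau$ and $h_{\sigma*\tau}(\PP)=h_\tau(\PP)$, with $\sigma*\tau$ as in \eqref{equation: star}.
\end{enumerate}
\end{proposition}

\begin{proof}
For i), choose a polarization whose Rosati involution induces complex conjugation on $E$; see \cite[Lem.~9.2]{Kot92}. For almost all $\PP$ it gives a perfect alternating pairing on $\mathcal H=H^1_{\mathrm{dR}}(A_\PP)$. The eigenspaces $\mathcal H_\tau$ have dimension $n$, and $\mathcal H_\tau$ is dual to $\mathcal H_{\overline\tau}$. The Cartier operator extends to the Verschiebung $\mathcal H\to\Omega_\PP$, which is surjective, and whose kernel $\mathcal N$ is the image of Frobenius; see \cite[\S5]{Oda69}. Both $\Omega_\PP$ and $\mathcal N$ are Lagrangian.

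The subspace $\Omega_{\sigma\tau,\PP}+\mathcal N_{\sigma\tau}$ is the preimage of $C(\Omega_{\sigma\tau,\PP})$ under the surjection $\mathcal H_{\sigma\tau}\to\Omega_{\tau,\PP}$. So it has codimension $r_\tau-h_\tau(\PP)$ in $\mathcal H_{\sigma\tau}$. Its orthogonal in $\mathcal H_{\sigma\overline\tau}$ is $\Omega_{\sigma\overline\tau,\PP}\cap\mathcal N$, the kernel of $C$ on $\Omega_{\sigma\overline\tau,\PP}$. This kernel has dimension $r_{\sigma\overline\tau}-h_{\overline\tau}(\PP)$, and $r_{\sigma\overline\tau}=n-r_{\sigma\tau}=r_{\overline\tau}$.

In ii), the prime $\p$ of $k$ below $\PP$ has degree one, and $\Omega_\PP=H^0(A_\p,\Omega^1)\otimes_{\F_p}\F_\PP$. The element $\sigma$ acts on this space as $1\otimes\sigma$, carrying $\Omega_{\tau,\PP}$ onto $\Omega_{\sigma*\tau,\PP}$. It preserves $C(\Omega_\PP)$, which is defined over $\F_p$.
\end{proof}

\section{Proof of Theorems \ref{theorem: main} and \ref{theorem: rank}}

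We first prove part i) of Theorem~\ref{theorem: rank}. We may assume that $r_\tau r_{\sigma\tau}\neq0$. Let $u_1,\dots,u_m$ be a basis of $K$ over $\tau E$. For $\xi\in K$ define $e_{ij}(\xi)\in E$ by $\xi u_j=\sum_i\tau(e_{ij}(\xi))u_i$. The matrices $(e_{ij}(\xi))$ give an embedding of $K$ into $\End^0(B)$, where $B=A_K^m$. Its image contains the diagonal copy of $E$, and hence the center of $\End^0(B_\C)$. The dimension of $B$ is $d=mg=n[K:\Q]/2$.

For $\gamma\in\Gal(K/\Q)$, let $W_\gamma\subseteq H^0(B,\Omega^1)=H^0(A_K,\Omega^1)^m$ be the eigenspace on which this copy of $K$ acts through $\gamma$. The definition of the $e_{ij}$ shows that
$$
\phi_\gamma\colon\Omega_{\gamma\tau}\longrightarrow W_\gamma\,,\qquad\omega\longmapsto\big(\gamma(u_1)\omega,\dots,\gamma(u_m)\omega\big)
$$
is well defined. These maps are injective and $\sum_\gamma r_{\gamma\tau}=d$, so they are isomorphisms. They remain so modulo almost all $\PP$. If $\sigma'=\Frob_\PP$, the congruence $\sigma'\gamma(u_i)\equiv\gamma(u_i)^p$ gives
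\begin{equation}\label{equation: shift}
C\circ\phi_{\sigma'\gamma}=\phi_\gamma\circ C\qquad\text{on }\Omega_{\sigma'\gamma\tau,\PP}\,.
\end{equation}

Take $W=W_\sigma$, and let $U\subseteq\Lie B$ be the annihilator of $\bigoplus_{\gamma\neq1}W_\gamma$. Then $b=r_{\sigma\tau}$, and $U$ is dual to $W_1$, so that $a=r_\tau$. By \eqref{equation: shift}, the Cartier operator sends the reduction of $W$ into that of $W_{\sigma'^{-1}\sigma}$. Hence the rank $h(\PP)$ of \S\ref{section: transcendence} is zero if $\Frob_\PP\neq\sigma$, and is $h_\tau(\PP)$ if $\Frob_\PP=\sigma$. The space $W$ is balanced by Proposition~\ref{proposition: balanced}, and Proposition~\ref{proposition: core} gives
$$
\mu_\sigma(h_\tau)\geq[K:\Q]\,\frac{ab}{2d}=\frac{r_\tau r_{\sigma\tau}}{n}\,.
$$

We turn to part ii). Let $Z$ be the center of $\End^0(A_K)$. The algebra $EZ$ is a product of fields $E_i\supseteq E$, and its primitive idempotents $\varepsilon_i$ give an isogeny between $A_K$ and a product $\prod A_i$. The center of $\End^0(A_i)=\varepsilon_i\End^0(A_K)\varepsilon_i$ is $\varepsilon_iZ$, which lies in $E_i$. After enlarging $K$, part i) applies to each pair $(A_i,E_i)$. Put $n_i=2\dim A_i/[E_i:\Q]$.

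The group $H$ permutes the embeddings $\tau'$ of the fields $E_i$ which extend $\tau$, and $h_\tau=\sum_{\tau'}h_{\tau'}$ at almost all primes. For an orbit $O$ of embeddings of $E_i$, put $r_O=\sum_{\tau'\in O}r_{\tau'}$ and $n_O=|O|\,n_i$. Then $\sum_Or_O=r_\tau$ and $\sum_On_O=n$. Part i) gives
$$
\mu_H\Big(\sum_{\tau'\in O}h_{\tau'}\Big)\geq\frac1{|H|}\sum_{\sigma\in H}\sum_{\tau'\in O}\frac{r_{\tau'}r_{\sigma\tau'}}{n_i}=\frac{r_O^2}{n_O}\,.
$$
By the Cauchy--Schwarz inequality, $\mu_H(h_\tau)\geq\sum_Or_O^2/n_O\geq r_\tau^2/n$.

Suppose now that $A_\Qbar$ has multiplication by a field $F\supseteq E$ of degree $2g$, and enlarge $K$ to contain its conjugates. The group $H=\Gal(K/\tau E)$ is transitive on the $n$ embeddings $\tau'$ of $F$ which extend $\tau$. Each $r_{\tau'}$ is $0$ or $1$, so that
\begin{equation}\label{equation: CM}
h_{\tau'}(\PP)\leq r_{\tau'}r_{\sigma\tau'}\qquad\text{when }\Frob_\PP=\sigma\,.
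\end{equation}
Summing over $\tau'$ and averaging over $H$ with the Chebotarev density theorem, we get $\mu_H(h_\tau)\leq r_\tau^2/n$. This completes the proof of Theorem~\ref{theorem: rank}.

Let us deduce Theorem~\ref{theorem: main}. Here $n=g$. Let $\tau$ be the embedding with $r_\tau\leq1$. By Proposition~\ref{proposition: symmetries}~i), for almost all $\PP$ with $\Frob_\PP\in\Gal(K/E)$, the prime $\PP$ is ordinary if and only if $h_\tau(\PP)=r_\tau$. If $r_\tau=0$, all these primes are ordinary. If $r_\tau=1$, then $h_\tau$ is the characteristic function of the ordinary ones among them, and parts i) and ii) follow from Theorem~\ref{theorem: rank}. Part iii) follows from part i) for the group $\Gal(K/E)$, which has index $2$.

To see that the constants are optimal, let $F_0$ be a totally real Galois field of degree $g$ and put $F=EF_0$. Choose a CM type of $F$ which contains exactly one embedding $\tau'$ extending $\tau$, and let $A$ be an abelian variety of this type over a number field. The signature of $(A,E)$ is $(g-1,1)$. Take $K\supseteq F$, and let $\PP$ be an ordinary prime outside a suitable finite set, with Frobenius element $\sigma$. Then $\sigma$ fixes $E$, since otherwise $C$ would send a space of dimension $g-1\geq2$ into a line. By \eqref{equation: CM} it also fixes $\tau'$, so $p$ splits completely in $F$. Such $\PP$ have proportion $1/g$ in $\Gal(K/E)$, and such $p$ have density $1/(2g)$. \qed

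\section{Proof of Theorem \ref{theorem: polyball}}

The field $E=\End^0(A_\Qbar)$ is totally real or CM. Let $K$ be admissible, and let $\PP$ be a prime with Frobenius element $\sigma|_K$ to which Proposition~\ref{proposition: symmetries} applies. The function $\tau\mapsto r_\tau-h_\tau(\PP)$ is invariant under $\tau\mapsto\sigma*\tau$ and under complex conjugation, the latter trivially if $E$ is totally real. It vanishes when $r_\tau=0$, hence also when $r_\tau=n$. By the transitivity hypothesis it is constant on $J$.

Fix $\tau\in J$ with $r_\tau=1$. We have shown that $\PP$ is ordinary if and only if $h_\tau(\PP)=1$. By Theorem~\ref{theorem: rank}~i), the ordinary primes have lower proportion at least $1/n$ in $\{\sigma|_K\}$. As $\sigma$ fixes $k$, the theorem follows. \qed

\section{Proof of Theorem \ref{theorem: GL2}}

After an isogeny we may assume that $\Oo_E\subseteq\End(A)$. The centralizer of $E$ in $\End^0(A_\Qbar)$ is a semisimple $E$-algebra. If it were larger than $E$, it would contain a commutative semisimple algebra of degree at least $2g$. Then $A_\Qbar$ would have complex multiplication and $Z$ would not be totally real. So $E$ is its own centralizer. In particular it contains $Z$, and $\End^0(A_\Qbar)$ is central simple of degree $t=[E:Z]$ over~$Z$.

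The components of $H^{1,0}(A_\C)$ and $H^{0,1}(A_\C)$ at a real embedding of $Z$ have the same dimension. They are thus isomorphic as modules over the corresponding matrix algebra. This gives $r_\tau=r_{\overline\tau}$, and since $n=2$ we have $r_\tau=1$ for all $\tau$.

Let $\sigma_0\in G_k$ have at most two orbits on the embeddings of $Z$. Let $O_1$ and $O_2$ be the sets of embeddings of $E$ lying over these orbits, where $|O_1|\geq g/2$ and $O_2$ may be empty. We treat $O_1$ by the method of Katz and Ogus, as in \cite{WZ25}, and $O_2$ by Theorem~\ref{theorem: rank}.

Choose a prime $\ell$, and decompose $V_\ell(A)\otimes\Qbar_\ell$ into the $g$ two-dimensional eigenspaces $V_\lambda$ of $E$. Take an admissible $K$ so large that the Zariski closure $G$ of the image of $G_K$ is connected. By Faltings' theorem \cite{Fal83}, $V_\ell(A)$ is a semisimple $G_K$-module with commutant $\End(A_K)\otimes\Q_\ell$. As $E$ is its own centralizer, each $V_\lambda$ is irreducible under $G$. The image of $G$ in $\GL(V_\lambda)$ therefore contains $\SL_2$. Consider the function
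$$
\Phi(\gamma)=\prod_\lambda\frac{\Tr(\gamma\mid V_\lambda)^2}{\det(\gamma\mid V_\lambda)}\,.
$$
On the irreducible variety $\sigma_0G$ over $\Qbar_\ell$, each trace takes all values. So $\Phi$ has a zero there without being identically zero, and it takes infinitely many values on $\sigma_0G_K$. Choose $\sigma\in\sigma_0G_K$ with $\Phi(\sigma)\notin\{0,1,\dots,4^g\}$. By continuity we may enlarge $K$ so that $\Phi$ avoids this finite set on all of $\sigma G_K$.

Let $\PP$ be a prime with Frobenius element $\sigma|_K$, outside a suitable finite set. The algebra $\End(A_K)\otimes\F_\PP$ is a product of algebras of $t\times t$ matrices, indexed by the embeddings of $Z$. The corresponding components of $\Omega_\PP$ have dimension $t$, so they are simple modules. As $C(\Omega_\PP)$ is a submodule, $h_\tau(\PP)$ depends only on $\tau|_Z$. By Proposition~\ref{proposition: symmetries}~ii) it is then constant on $O_1$ and constant on $O_2$.

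We claim that $h_\tau(\PP)=1$ on $O_1$. The prime $\p$ of $k$ below $\PP$ has degree one. Let $\pi$ and $\pi'$ be the Frobenius and Verschiebung endomorphisms of $A_\p$. The $E$-linear trace $a_\p$ and determinant $\delta_\p$ of $\pi$ lie in $\Oo_E$ (see \cite[Chap.~II]{Rib76}), all the conjugates of $a_\p$ have absolute value at most $2\sqrt p$, and
$$
\pi^2-a_\p\pi+\delta_\p=0\,.
$$
Since $\pi$ kills differentials, $\tau(\delta_\p)\equiv0\pmod\PP$ for all $\tau$, and so $p$ divides $\delta_\p$. Multiplying the equation by $\pi'$ and dividing by $p$, we get $a_\p=\pi+(\delta_\p/p)\pi'$. Now $\pi'$ acts on $H^0(A_\p,\Omega^1)$ as the Cartier operator. Hence $a_\p$ sends $\Omega_\PP$ into $C(\Omega_\PP)$, and $\tau(a_\p)\equiv0\pmod\PP$ whenever $h_\tau(\PP)=0$.

If the claim failed, $p^{|O_1|}$ would thus divide $\Nm_{E/\Q}(a_\p)$, and $\Nm_{E/\Q}(a_\p)^2/p^g$ would be an integer between $0$ and $4^g$. But this number is the value of $\Phi$ at a Frobenius element at $\p$, which can be taken in $\sigma G_K$. This proves the claim.

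If $O_2$ is empty, all the primes $\PP$ under consideration are ordinary. Otherwise fix $\tau\in O_2$. Then $\PP$ is ordinary if and only if $h_\tau(\PP)=1$. By Theorem~\ref{theorem: rank}~i), the ordinary primes have lower proportion at least $1/2$ in $\{\sigma|_K\}$. In both cases the theorem follows, since $\sigma$ fixes $k$. \qed

\section{Proof of Corollary \ref{corollary: threefolds}}

If $A_\Qbar$ is not simple, its simple factors have dimension at most $2$. Over a finite extension of $k$, each of them is ordinary at a set of primes of density $1$ (see \cite{Ogu82} and \cite{Saw16}), and the result follows. If $A_\Qbar$ is simple, then by Albert's classification $E=\End^0(A_\Qbar)$ is a sextic CM field, an imaginary quadratic field, or a totally real cubic field. In the first case, almost all the primes of degree one of an admissible field are ordinary, by Proposition~\ref{proposition: symmetries}~i). The second case is \cite[Thm.~1]{Fit24}, or Theorem~\ref{theorem: main}.

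In the third case $r_\tau=1$ for all $\tau$. Suppose that $G_k$ moves one of the three eigenlines. If some element permutes them cyclically, Theorem~\ref{theorem: polyball} applies. Otherwise some element acts as a transposition. This cannot happen if $E$ is Galois, because the action \eqref{equation: star} is then by translations under a group of order $3$. So $E$ has no nontrivial automorphism, and all the endomorphisms of $A_\Qbar$ are defined over~$k$. Then \eqref{equation: star} is the usual action on the embeddings of $E$, and Theorem~\ref{theorem: GL2} applies. \qed

\begin{remark}\label{remark: limits}
In the case excluded from Corollary~\ref{corollary: threefolds}, Theorem~\ref{theorem: rank} shows that each of the three functions $h_\tau$ vanishes on at most half of every Frobenius class. This leaves open the possibility that their three zero sets together cover the primes of degree one. Similarly, for an imaginary quadratic field of signature $(r,s)$, the theorem bounds the mean of $r_\tau-h_\tau$ over the split primes by $rs/(r+s)$, which is less than $1$ only if $\min(r,s)\leq1$. Varieties with complex multiplication attain this bound. To reach larger signatures one would therefore need either information beyond the mean rank or an estimate that fails for those varieties.
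\end{remark}

\begin{thebibliography}{CLMPT25}

\bibitem[Ban26]{Ban26} W.D. Banks, \emph{Landau--Siegel zeros over a base field and effective Brauer--Siegel}, arXiv:2610.31402 (2026).

\bibitem[Bos01]{Bos01} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{93} (2001), 161--221.

\bibitem[CC85]{CC85} D.V. Chudnovsky and G.V. Chudnovsky, \emph{Pad\'e approximations and Diophantine geometry}, Proc. Nat. Acad. Sci. U.S.A. \textbf{82} (1985), 2212--2216.

\bibitem[CLMPT25]{CLMPT25} V. Cantoral Farf\'an, W. Li, E. Mantovan, R. Pries, and Y. Tang, \emph{Positive density of primes of ordinary reduction for abelian varieties of simple signature}, arXiv:2508.11174 (2025).

\bibitem[Fal83]{Fal83} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

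\bibitem[Fis05]{Fis05} S. Fischler, \emph{Interpolation on algebraic groups}, Compositio Math. \textbf{141} (2005), 907--925.

\bibitem[Fit24]{Fit24} F. Fit\'e, \emph{Ordinary primes for some varieties with extra endomorphisms}, Publ. Mat. \textbf{68} (2024), 27--40; arXiv:2005.10185.

\bibitem[Her12]{Her12} M. Herblot, \emph{Algebraic points on meromorphic curves}, preprint (2012).

\bibitem[Kot92]{Kot92} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. \textbf{5} (1992), 373--444.

\bibitem[Lau91]{Lau91} M. Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque \textbf{198--200} (1991), 209--230.

\bibitem[Noo95]{Noo95} R. Noot, \emph{Abelian varieties---Galois representations and properties of ordinary reduction}, Compositio Math. \textbf{97} (1995), 161--171.

\bibitem[Oda69]{Oda69} T. Oda, \emph{The first de Rham cohomology group and Dieudonn\'e modules}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{2} (1969), 63--135.

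\bibitem[Ogu82]{Ogu82} A. Ogus, \emph{Hodge cycles and crystalline cohomology}, in Hodge cycles, motives, and Shimura varieties, Lecture Notes in Math. \textbf{900}, Springer, 1982.

\bibitem[Ope26]{Ope26} OpenAI, \emph{Uniform exclusion of Landau--Siegel zeros}, preprint, October 1, 2026, \url{https://github.com/openai/math}.

\bibitem[Phi86]{Phi86} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France \textbf{114} (1986), 355--383; errata and addenda, ibid. \textbf{115} (1987), 397--398.

\bibitem[Pin98]{Pin98} R. Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}, J. reine angew. Math. \textbf{495} (1998), 187--237.

\bibitem[Rib76]{Rib76} K.A. Ribet, \emph{Galois action on division points of abelian varieties with real multiplications}, Amer. J. Math. \textbf{98} (1976), 751--804.

\bibitem[Saw16]{Saw16} W. Sawin, \emph{Ordinary primes for abelian surfaces}, C. R. Math. Acad. Sci. Paris \textbf{354} (2016), 566--568.

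\bibitem[Suh20]{Suh20} J. Suh, \emph{Ordinary primes in Hilbert modular varieties}, Compositio Math. \textbf{156} (2020), 647--678.

\bibitem[Tan18]{Tan18} Y. Tang, \emph{Cycles in the de Rham cohomology of abelian varieties over number fields}, Compositio Math. \textbf{154} (2018), 850--882.

\bibitem[WZ25]{WZ25} T. Wang and P. Zhang, \emph{Ordinary primes for $\GL_2$-type abelian varieties and weight $2$ modular forms}, arXiv:2503.21111 (2025).

\end{thebibliography}

\end{document}
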